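\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}[section]
\newtheorem{LEM}[THM]{Lemma}
\newtheorem{PRP}[THM]{Proposition}
\newtheorem{COR}[THM]{Corollary}
\theoremstyle{definition}
\newtheorem{EXA}[THM]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\ind}{\mathbf 1}
\newcommand{\vep}{\varepsilon}

\begin{document}
\title[Strict monotonicity of the velocity]{Strict monotonicity of the velocity in 2-valued random environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a random walk on $\Z^d$ in an i.i.d.\ environment that takes two values, with probabilities $p$ and $1-p$. No ellipticity is assumed. We prove that the velocity is a continuous and strictly monotone function of $p\in[0,1]$, provided that the two local drifts differ and the walk is not confined to a line. In particular the velocity vanishes for at most one $p$. This proves a conjecture of Holmes and Salisbury for the orthant model, which we show to be ballistic for every $p\ne\frac12$ in every dimension $d\ge2$.
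\end{abstract}
\maketitle

\section{Introduction}

The following random walk in random environment (RWRE) motivates this paper.

\begin{EXA}[orthant model]\label{exa:orthant}
Let $d\ge2$. Give each site of $\Z^d$, independently, type 1 with probability $p$ and type 2 otherwise. From a site of type 1 the walker takes a uniformly chosen step in $\{e_1,\dots,e_d\}$. From a site of type 2 it takes a uniformly chosen step in $\{-e_1,\dots,-e_d\}$.
\end{EXA}

Holmes and Salisbury \cite{HS14} proved that for $d=2$ the speed in direction $(1,1)$ is non-decreasing in $p$, and conjectured that it is strictly increasing. In \cite{HS17} they showed that it is positive above an oriented percolation threshold, numerically about $0.5956$. For this example our results say that, in every dimension $d\ge2$:
\begin{itemize}
\item[(i)] the speed in direction $(1,\dots,1)$ is continuous and strictly increasing on $[0,1]$;
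\item[(ii)] the walk is ballistic for every $p\neq\frac12$;
\item[(iii)] for every $p$, the probability of a linear deviation from the law of large numbers decays faster than any power.
\end{itemize}
The conjecture in \cite{HS14} about recurrence at $p=\frac12$ is not addressed here.

Section \ref{sec:model} states the results for general 2-valued environments and describes earlier work. Section \ref{sec:coupling} sets up the coupling. Section \ref{sec:renorm} proves continuity by renormalisation. Section \ref{sec:compare} contains two comparison estimates. Section \ref{sec:gap} uses them to show that increasing $p$ has at least a diffusive effect on the walk, and Section \ref{sec:strict} upgrades this to a linear effect. Section \ref{sec:uniform} lists consequences for planar models.

\subsection{The model and main results}\label{sec:model}

Let $\gamma^1,\gamma^2$ be probability measures on $\{\pm e_1,\dots,\pm e_d\}$, with supports $E^1,E^2$ and means $u_1,u_2$. The environment $(\omega_x)_{x\in\Z^d}$ is i.i.d., with $\omega_x=\gamma^1$ (\emph{type 1}) with probability $p$ and $\omega_x=\gamma^2$ (\emph{type 2}) otherwise. Given $\omega$, the walk $X$ starts at the origin $o$ and steps from $x$ to $x+e$ with probability $\omega_x(e)$. We write $P$ and $E$ for the annealed law and expectation. Let $N_t$ be the number of departures from sites of type 1 in the first $t$ steps. We use the following law of large numbers.

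\begin{THM}[Holmes and Salisbury \cite{HS26}]\label{thm:lln}
Suppose $u_1\ne u_2$. For each $p\in[0,1]$ there is a deterministic $\theta(p)$ such that, almost surely,
\[
N_t/t\to\theta(p),\qquad X_t/t\to v[p]:=\theta(p)u_1+(1-\theta(p))u_2 .
\]
\end{THM}

The monotonicity theorem of \cite{HS14} says that $\theta$ is non-decreasing. Our standing assumption is
\begin{equation}\label{eq:H}
u_1\neq u_2,\quad\text{and $E^1\cup E^2$ is not contained in a single coordinate axis.}
\end{equation}

\begin{THM}\label{thm:main}
Assume \eqref{eq:H}. Then $\theta$ is a continuous, strictly increasing bijection of $[0,1]$. Thus $p\mapsto v[p]$ is a homeomorphism from $[0,1]$ onto the segment from $u_2$ to $u_1$.
\end{THM}

\begin{COR}\label{cor:zero}
Assume \eqref{eq:H}. If $o$ lies on the segment from $u_2$ to $u_1$, then $v[p]=o$ for exactly one $p$. Otherwise $v[p]\ne o$ for all $p$.
\end{COR}

\begin{THM}\label{thm:ld}
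Assume \eqref{eq:H}. For all $p\in[0,1]$, $\vep>0$ and $M<\infty$,
\[P(|X_t-tv[p]|>\vep t)=O(t^{-M}).\]
\end{THM}

Neither part of \eqref{eq:H} can be dropped from Theorem \ref{thm:main}. If $u_1=u_2$, the velocity is constant. On a line, with elliptic $\gamma^1,\gamma^2$ of opposite drifts, the velocity vanishes on a whole interval of $p$ \cite{Sol75}. In Example \ref{exa:orthant} symmetry gives $v[\frac12]=o$, so (i)--(iii) follow.

Earlier results in this direction need extra hypotheses. Ballisticity of the orthant model was known above percolation thresholds \cite{HS17,Bee21}. Holmes and Sun \cite{HSun} used the lace expansion to prove monotonicity for partially random environments with a sufficiently transient deterministic component. Two recent preprints \cite{OAI} announce the directional 0-1 law for elliptic environments, and that directional transience implies ballisticity for uniformly elliptic ones. These statements do not identify the transient values of $p$, and we do not use them.

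The closest analogue of Theorem \ref{thm:main} is the strict monotonicity theorem of Conchon-Kerjan, Kious and Rodriguez \cite{CKR} for a walk on the one-dimensional exclusion process. As they do, we trade a change of scale against a small change of density. Their environment evolves in time, whereas ours is static.

Several tools come from elsewhere. The coupling is from \cite{HS14}, in the planar form of \cite{HS26}. The renormalisation of ordered paths is in the spirit of \cite{BHT}. The sharp threshold estimate combines Talagrand's inequality \cite{Tal94} with an approximate translation invariance, as suggested by the use of symmetry in \cite{FK} and of averaging in \cite{BKS}.

\section{The coupling}\label{sec:coupling}

We assume \eqref{eq:H} from now on. A sequence indexed by $T$ is \emph{negligible} if it is $O(T^{-M})$ for every $M$. An \emph{interval} of parameters is a compact subinterval of $(0,1)$ with non-empty interior. Constants $c,C>0$ may depend on $\gamma^1,\gamma^2$ and on intervals and exponents that have been fixed, but not on scales. ``By symmetry'' means by exchanging the two types.

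\subsection{Paths}

Let $U=(U_x)_{x\in\Z^d}$ be i.i.d.\ uniform on $[0,1]$. The site $x$ has type 1 at parameter $p$ if $U_x<p$. Independently, take two \emph{stacks} $(\xi^1_i)_{i\ge1}$ and $(\xi^2_j)_{j\ge1}$ of independent steps with laws $\gamma^1$ and $\gamma^2$. For $z=(i,j)\in\Z_+^2$ put $|z|=i+j$ and
\[
\varphi(z)=\xi^1_1+\dots+\xi^1_i+\xi^2_1+\dots+\xi^2_j .
\]
A \emph{path} in $\Z^2_+$ takes right steps $(1,0)$ and up steps $(0,1)$, and is indexed so that $|z|$ is the time. The \emph{$p$-path} steps right from $z$ if $U_{\varphi(z)}<p$, and up otherwise. Write $\pi^p_t(z)$ for the position at time $t\geq|z|$ of the $p$-path from $z$, and $N^p_t(z)$ for its first coordinate. We omit $z$ when $z=(0,0)$. Then $X_t=\varphi(\pi^p_t)$ is the RWRE and $N_t=N^p_t$. By translation invariance, the increments of the $p$-path from a fixed $z$ have a law that does not depend on $z$.

Two paths cannot exchange order without meeting. Hence, given the stacks, $N^p_t(z)$ does not decrease if $z$ is moved right with $|z|$ fixed, or if sites are changed to type 1. It does not increase if some steps are forced to go up. We call these facts \emph{monotonicity}.

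Let $\tilde U$ be an independent copy of $U$. A tilde denotes an object built from $\tilde U$ and the \emph{same} stacks. Let $\F_{(i,j)}$ be generated by $U$, $\tilde U$, any other auxiliary fields on $\Z^d$, and $\xi^1_1,\dots,\xi^1_i,\xi^2_1,\dots,\xi^2_j$. A random point $V$ is a \emph{stopping point} if $\{V=z\}\in\F_z$ for every $z$. The stack entries beyond $V$ are then independent of $\F_V$ and have their original law. A path is \emph{adapted} if, for every $z$, the events that it visits $z$ and that it steps right from $z$ lie in $\F_z$.

Fix $t\geq 0$ and a non-decreasing 1-Lipschitz function $\psi$. Let $f^p(x)$ be the expectation of $\psi(N^p_t)$ given $U$, for the walk started at $x$. We call $f^p$ a \emph{progress function}. It is bounded, stationary in $x$, and increasing in the set of type 1 sites, and $f^p(o)$ depends on finitely many sites. Inside expectations we abbreviate $f^p(o)$ to $f^p$. Monotonicity, applied to the first step, gives
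\begin{equation}\label{eq:progress}
f^p(x)\ge\sum_e\gamma^2(e)f^p(x+e)-1,\qquad
f^p(x)\ge\sum_e\omega_x(e)f^p(x+e)-1 .
\end{equation}
When $\psi$ is the identity we write $F^p_t$ for $f^p$, and we put $m_t(p)=EN^p_t$. For a stopping point $V$, the conditional mean given $\F_V$ of the number of right steps among the first $t$ steps of the $p$-path from $V$ is $F^p_t(\varphi(V))$.

The \emph{gap} of an interval $I=[p_1,p_2]$ is
\[
G_I(T)=1+\max_{t\le T}\big(m_t(p_2)-m_t(p_1)\big).
\]

\begin{LEM}\label{lem:poincare}
For $p\in I$ and $t\le T$,
\[
E|F^p_t-m_t(p)|\le E|N^p_t-\tilde N^p_t|\le(2+|I|^{-1})\,G_I(T).
\]
\end{LEM}
\begin{proof}
The first inequality is Jensen's. Given the stacks, $\{N^p_t\ge n\}$ is an increasing event. By the Poincar\'e inequality and Russo's formula, its variance is at most $p(1-p)$ times the derivative of its probability. Summing over $n$ gives $E|N^p_t-\tilde N^p_t|\le m_t'(p)$. Choose $p_*\in I$ with $m_t'(p_*)\le G_I(T)/|I|$. By monotonicity $E|N^p_t-N^{p_*}_t|\le G_I(T)$, and likewise with tildes.
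\end{proof}

\subsection{The transverse coordinate}

By \eqref{eq:H} there is a unit vector $\ell$ that is orthogonal to $u_1-u_2$ but not to all of $E^1\cup E^2$. Put
\[
\beta=u_1\cdot\ell=u_2\cdot\ell,\qquad Y(z)=\varphi(z)\cdot\ell,\qquad w(T)=\sqrt T+|\beta|T .
\]
Let $Y_t$ be the value of $Y$ after $t$ steps of an adapted path. Then $Y_t-\beta t$ is a martingale with bounded increments, also conditionally on $U$. Azuma's inequality gives
\begin{equation}\label{eq:azuma}
P\Big(\max_{t\le T}|Y_t-Y_0|>\lambda w(T)\,\Big|\,U\Big)\le Ce^{-c\lambda^2}.
\end{equation}

\begin{LEM}\label{lem:occupation}
Let $\lambda\ge1$. Consider an adapted path from a stopping point $V$, made of $k$ blocks of $T$ steps, and let $y$ be $\F_V$-measurable. Call a block \emph{balanced} if it has at least $T/\lambda$ steps of each kind. Outside an event of probability $Cke^{-c\lambda^2}$, at most $C\lambda^3\sqrt k$ balanced blocks start at a point with $|Y-y|\le3\lambda w(T)$.
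\end{LEM}
\begin{proof}
We may assume that $|Y_t-Y_0-\beta t|\le\lambda\sqrt{kT}$ for all $t\le kT$. If $\beta\ne0$, this confines the indices of the blocks in question to an interval of length $C\lambda\sqrt k$.

Let $\beta=0$. Then one kind of step has positive variance in direction $\ell$. Let $x=4\lambda\sqrt T$, and let $n$ count the steps of that kind taken from points with $|Y-y|\le x$. Define a convex function $\Psi$ by $\Psi(y)=\Psi'(y)=0$ and $\Psi''=\ind_{[y-x-1,y+x+1]}$. The compensator of $\Psi(Y_t)$ at time $kT$ is at least $cn$, and the martingale part has increments at most $2(x+1)$. Also $|\Psi(Y_{kT})-\Psi(Y_0)|\le(x+1)\lambda\sqrt{kT}$. Azuma's inequality therefore gives $n\le C\lambda^2T\sqrt k$ outside an event of probability $Ce^{-c\lambda^2}$. By \eqref{eq:azuma} we may assume that $Y$ moves by at most $\lambda\sqrt T$ within each block. Each block in question then contributes at least $T/\lambda$ to $n$.
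\end{proof}

\section{Renormalisation and continuity}\label{sec:renorm}

The next lemma expresses the fact that one bad region of the environment can affect only about $\sqrt k$ out of $k$ blocks.

\begin{LEM}\label{lem:renorm}
Let $0<\vep<\frac1{10}$ and let $M\ge2$ be an integer. There is a $C$ such that the following holds for all $p,k,T$. Let $n_0,n_1$ be integers with $k^{-\vep}T\le n_0\le n_1\le(1-k^{-\vep})T$, and put $q_i=P(N^p_T<n_i)$. Then
\[
P\big(N^p_{kT}<kn_1-Ck^{1/2+3\vep}(n_1-n_0)\big)\le k^2q_0+(k^2q_1)^M+Ce^{-k^\vep}.
\]
\end{LEM}
\begin{proof}
Put $\lambda=k^\vep$ and $w=w(T)$. For $0\le b\le l\le k$, let $z(l,b)$ be the point at time $lT$ with first coordinate $ln_1-b(n_1-n_0)$. A \emph{coarse path} starts at $z(0,0)$ and goes from $z(l,b)$ either to $z(l+1,b)$ or, by a \emph{short} step, to $z(l+1,b+1)$.

Consider the at most $k^2$ points with $l<k$. Call one \emph{bad} if the $p$-path from it makes fewer than $n_1$ right steps in its first $T$ steps. Outside an event of probability $k^2q_0$, all these $p$-paths make at least $n_0$ right steps. By monotonicity, $\pi^p$ then stays weakly to the right of the coarse path $\Gamma$ that takes a short step exactly at the bad points. So it suffices to bound the number of short steps of $\Gamma$.

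The \emph{window} of a point consists of the next $T$ entries of each stack. Outside an event of probability $Ck^2e^{-c\lambda^2}$, every partial sum of either stack within every window has $\ell$-component at most $\lambda w/2$ in absolute value. On this event, which is determined by the stacks, $|Y|\le k\lambda w$ at all our points. Moreover, whether $z$ is bad depends on $U$ only in the slab $|x\cdot\ell-Y(z)|\le\lambda w$.

Call two points \emph{separated} if their windows are disjoint and their $Y$-values differ by more than $2\lambda w$. Given the stacks, pairwise separated points are bad independently. The conditional probability that $z$ is bad is a function of its window, with mean $q_1$. Hence, up to the events already discarded, the probability that some $M$ pairwise separated points are bad is at most $(k^2q_1)^M$.

Suppose that there are no such $M$ points, and take a maximal separated family of bad points on $\Gamma$. Each coarse step increases both coordinates by at least $T/\lambda$. So points of $\Gamma$ that are at least $\lambda$ coarse steps apart have disjoint windows. It follows that every bad point of $\Gamma$ lies in a set
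\[
\mathcal N=\big\{z(l,b):\ |l-l_j|<\lambda\ \text{ or }\ |Y(z(l,b))-y_j|\le3\lambda w\ \text{ for some }j\le M\big\},
\]
where $0\le l_j<k$ and the $y_j$ are multiples of $\lambda w$ in $[-k\lambda w,k\lambda w]$.

Fix one of the at most $(3k^2)^M$ choices of $(l_j,y_j)_{j\le M}$. Let $\Gamma'$ be the coarse path that takes a short step exactly at the points of $\mathcal N$. If all bad points of $\Gamma$ lie in $\mathcal N$, then by the ordering of paths $\Gamma$ has no more short steps than $\Gamma'$. Fill in each coarse step of $\Gamma'$ by right steps followed by up steps. The resulting path is adapted and all its blocks are balanced. By Lemma \ref{lem:occupation}, it has at most $C\lambda^3\sqrt k$ short steps, outside an event of probability $Cke^{-c\lambda^2}$. A union bound over the choices completes the proof.
\end{proof}

\begin{LEM}\label{lem:apriori}
For $p>0$, the probability $P(N^p_T<T(\log T)^{-7})$ is negligible.
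\end{LEM}
\begin{proof}
Let $n=\lceil(\log T)^2\rceil$. Some coordinate of a random walk with step law $\gamma^2$ leaves any interval of length $2n$ within $n^2$ steps with probability at least $c$. So the first $n^3$ positions of this walk include $n$ distinct sites, except with probability $Ce^{-cn}$. Thus the $p$-path from a given point begins with $n^3$ up steps with probability at most $Ce^{-cn}+(1-p)^n$. If this happens at no $z$ with $|z|\le T$, then $N^p_T\ge\lfloor T/n^3\rfloor$.
\end{proof}

\begin{PRP}\label{prp:criterion}
Let $p_*>0$. Let $\rho(t)$ be either $(\log t)^{-7}$ or a constant in $(0,\frac12)$, and suppose that $P(N^{p_*}_t<\rho(t)t)$ is negligible. There is a $k_*$ with the following property. If $p\ge p_*$ and
\[
k_*\le k\le T^{10},\qquad 2k^{-1/100}\le\min(\rho(T),1-x),\qquad P(N^p_T<xT)\le k^{-10},
\]
then $P(N^p_t<(x-k^{-1/4})t)$ is negligible in $t$. In particular $\theta(p)\ge x-k^{-1/4}$.
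\end{PRP}
\begin{proof}
Starting from $(k_0,T_0,x_0)=(k,T,x)$, put
\[
k_{j+1}=\lceil k_j^{3/2}\rceil,\qquad T_{j+1}=k_jT_j,\qquad x_{j+1}=x_j-k_j^{-1/3}.
\]
For $k_*$ large, the conditions $k_j\le T_j^{10}$ and $2k_j^{-1/100}\le\min(\rho(T_j),1-x_j)$ persist, and $x_j\ge x-\frac12k^{-1/4}$.

We claim that $P(N^p_{T_j}<x_jT_j)\le k_j^{-10}$ for all $j$. Assume this for $j$. Apply Lemma \ref{lem:renorm} to $k_j$ blocks of length $T_j$, with
\[
\vep=\tfrac1{100},\qquad M=2,\qquad n_0=\lceil\rho(T_j)T_j\rceil,\qquad n_1=\max(n_0,\lceil x_jT_j\rceil).
\]
Since $q_0\le k_j^{-20}$, the resulting bound is $k_j^{-18}+k_j^{-16}+Ce^{-k_j^\vep}\le k_{j+1}^{-10}$. This proves the claim.

For $T_{j+1}\le t<T_{j+2}$, apply the lemma with the same $n_0,n_1$, with arbitrary $M$, and with $k'=\lfloor t/T_j\rfloor\in[k_j,k_jk_{j+1}]$ blocks. For large $j$ we get $N^p_t\ge(x_{j+1}-k_j^{-1})t$, except with probability
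\[
4k_j^5q_0+(4k_j^{-5})^M+Ce^{-k_j^\vep}.
\]
As $t$ is at most a fixed power of $k_j$ and $M$ is arbitrary, this is negligible.
\end{proof}

\begin{COR}\label{cor:cont}
\begin{itemize}
\item[(a)] For each interval $I$ there is a $\rho>0$ such that $P(N^p_t\notin[\rho t,(1-\rho)t])$ is negligible, uniformly in $p\in I$.
\item[(b)] The function $\theta$ is continuous on $[0,1]$, and $P(|N^p_t-\theta(p)t|>\vep t)$ is negligible for all $p$ and $\vep>0$.
\end{itemize}
\end{COR}
\begin{proof}
(a) Apply Proposition \ref{prp:criterion} at the left endpoint of $I$, with $T$ large, $k=T$ and $x=(\log T)^{-7}$. Its hypotheses hold by Lemma \ref{lem:apriori}. Now use monotonicity and symmetry.

(b) Let $p>0$ and $x<\theta(p)$. By (a) we may take $p_*=p/2$ and a constant $\rho$ in Proposition \ref{prp:criterion}. Fix a large $k$. By Theorem \ref{thm:lln} there is a large $T$ with $P(N^p_T<xT)<k^{-10}$. This probability is a polynomial in $p$, so the inequality holds for nearby parameters too. The proposition gives lower semicontinuity of $\theta$ at $p$, and the lower tail bound. Both are trivial at $p=0$. The rest follows by symmetry.
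\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ld}]
Combine Corollary \ref{cor:cont}(b) with Azuma's inequality for the martingale $X_t-N_tu_1-(t-N_t)u_2$.
\end{proof}

\section{Two comparison estimates}\label{sec:compare}

\subsection{The environment seen from a path}

The position of the walk is correlated with the environment, so it might favour the rare sites at which a progress function is atypical. We bound this effect by the distance from the path to a point that does not depend on the environment. Below, $f^\pm$ denote positive and negative parts.

\begin{LEM}\label{lem:transport}
Let $f=f^p$ be a progress function, with $p$ in a fixed interval. Let $V$ be a stopping point and let $A\in\F_V$. Let $V'$ be a random point such that $U$ is independent of $V'$ and the stacks jointly. Then for all $\Lambda\ge1$,
\[
E[f^\pm(\varphi(V));A]\le C\Big(\Lambda^{-1}E\big[|V-V'|;A\big]+\Lambda^2(1+Ef^\pm)\Big).
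\]
\end{LEM}
\begin{proof}
By symmetry it suffices to treat $D=f^-$. Take $\rho$ from Corollary \ref{cor:cont}(a). An \emph{$n$-move} follows the $p$-path until the first coordinate is divisible by $n$, for at most $\lceil n/\rho\rceil$ steps. If no such coordinate is reached, the move \emph{fails}. Otherwise it continues with up steps until it reaches a point of $n\Z^2$.

Starting from $V$, make $n$-moves for $n=1,2,4,\dots$ in turn. Stop at the first value $n^*$ for which the move does not fail and ends at a point $z$ with $D(\varphi(z))\le n^*$. This defines an adapted path, which has made at most $Cn$ steps by the end of the $n$-move. By \eqref{eq:progress}, $D\circ\varphi$ plus the number of steps is a submartingale along it. We show below that $n^*$ is integrable on $A$, so optional stopping gives
\[
E[D(\varphi(V));A]\le C\,E[n^*;A].
\]

Let $S_n(x)$ be the probability, given $U$, that the walk from $x$ makes fewer than $n$ departures from type 1 sites in $\lceil n/\rho\rceil$ steps. Then $ES_n(o)\le Cn^{-6}$. Suppose that $n^*>n$ and $|V-V'|\le\Lambda n$. Then the $n$-move takes place within distance $C\Lambda n$ of $V'$, and one of the following occurs.
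\begin{itemize}
\item It ends at a point of $n\Z^2$ at which $D\circ\varphi>n$.
\item It starts at a point at which $S_n\circ\varphi>n^{-2}$.
\item It starts at a point at which $S_n\circ\varphi\le n^{-2}$, and it fails.
\end{itemize}
The last event has probability at most $n^{-2}$. For the first two, condition on $V'$ and the stacks, which leaves the law of $U$ unchanged. Union bounds over $C\Lambda^2$ and $C\Lambda^2n^2$ points respectively give
\[
P(n^*>n,A)\le P(|V-V'|>\Lambda n,A)+C\Lambda^2P(D(o)>n)+C\Lambda^2n^{-2}.
\]
Multiply by $n$ and sum over powers of two.
\end{proof}

We record three consequences, for $p\in I$ and $t,u\le T$. By Lemma \ref{lem:poincare}, if $V,V'$ are as above and $E|V-V'|\le CG_I(T)$, then
\begin{equation}\label{eq:seen}
E|F^p_u(\varphi(V))-m_u(p)|\le CG_I(T).
\end{equation}
Taking $V=\pi^p_t$ and $V'=\tilde\pi^p_t$ gives
\begin{equation}\label{eq:additive}
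|m_{t+u}(p)-m_t(p)-m_u(p)|\le CG_I(T).
\end{equation}
Finally, $m_{kT}(p)=\sum_{l<k}EF^p_T(\varphi(\pi^p_{lT}))$. So for all real $y$ and $\Lambda\ge1$,
\begin{equation}\label{eq:dense}
m_{kT}(p)\ge ky-Ck\Big(\Lambda^{-1}G_I(kT)+\Lambda^2\big(1+E(y-F^p_T)^+\big)\Big).
\end{equation}
These constants are uniform over subintervals $I$ of a fixed interval with $|I|$ bounded below.

\subsection{A sharp threshold}

Let $A$ be an increasing event depending on finitely many sites, and let $\iota_x$ be the probability that $x$ is pivotal. Russo's formula and Talagrand's inequality \cite[Corollary 1.2]{Tal94} give, for $p$ in a fixed interval,
\begin{equation}\label{eq:talagrand}
\frac{d}{dp}P_p(A)=\sum_x\iota_x\ge cP_p(A)(1-P_p(A))\log\frac1{\max_x\iota_x}.
\end{equation}

\begin{LEM}\label{lem:sharp}
For each interval $[p_1,p_2]$ there is a $c_0\in(0,1)$ such that the following holds for all large $W$. If the progress functions $f^p$, with common $t$ and $\psi$, satisfy $E|f^p|\le W$ for all $p\in[p_1,p_2]$, then
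\[
\min\big(E(f^{p_1})^+,\,E(f^{p_2})^-\big)\le W^{1-c_0}.
\]
\end{LEM}
\begin{proof}
Write $f=f^p$. Let $Q$ be the kernel that stays put with probability $\frac12$ and otherwise makes a $\gamma^2$-step. By \eqref{eq:progress}, $f-Qf\ge-\frac12$, and this difference has mean zero. Hence $E|f-Qf|\le1$ and $E|f-Q^nf|\le n$. Fix $e\in E^2$. The kernel $Q$ dominates a positive multiple of the uniform law on $\{o,e\}$, so $Q^n(o,\cdot)$ and $Q^n(e,\cdot)$ are within $C/\sqrt n$ in total variation. Taking $n=\lceil W^{2/3}\rceil$ gives
\[
E|f(o)-f(e)|\le2n+CW/\sqrt n\le CW^{2/3}.
\]

Let $A_y=\{f(o)>y\}$, and let $q(y)$ be the probability of its symmetric difference with $\{f(e)>y\}$. Then $\int q(y)\,dy\le CW^{2/3}$. The pivotal probabilities of $A_y$ satisfy $p(1-p)\iota_x=E[\ind_{A_y}(\ind_{\{U_x<p\}}-p)]$, and therefore $|\iota_x-\iota_{x+e}|\le Cq(y)$.

Put $K=W^{1/6}$ and suppose $q(y)\le1/K$. If $\max_x\iota_x>K^{-1/4}$, then at least $cK^{3/4}$ sites have $\iota_x\ge\frac12K^{-1/4}$, so $\sum_x\iota_x\ge c\sqrt K$. Otherwise we apply \eqref{eq:talagrand}. In both cases
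\[
\frac d{dp}P(A_y)\ge c\log W\,\big(P(A_y)(1-P(A_y))-Kq(y)\big).
\]
This also holds, trivially, when $q(y)>1/K$.

Let $\bar p$ be the midpoint of $[p_1,p_2]$. If $P(A_0)\ge\frac12$ at $\bar p$, integrate over $y<0$. For $p\ge\bar p$ this gives
\[
-\frac d{dp}Ef^-\ge c\log W\,\big(\tfrac12Ef^--CW^{5/6}\big),
\]
whence $E(f^{p_2})^-\le W^{1-c}+CW^{5/6}$. Otherwise integrate over $y>0$. For $p\le\bar p$ this gives $\frac d{dp}Ef^+\ge c\log W(\frac12Ef^+-CW^{5/6})$, and the same bound follows for $E(f^{p_1})^+$.
\end{proof}

A large gap therefore grows linearly over a polynomial range of scales, at the price of widening the interval.

\begin{LEM}\label{lem:widen}
Let $I$ lie in the interior of the interval $I'$. There is an $\eta_0\in(0,\frac12)$ such that, for all large $r$ and all integers $1\le k\le r^{\eta_0}$,
\[
G_I(T)\ge r\quad\Longrightarrow\quad G_{I'}(kT)\ge kr/4 .
\]
\end{LEM}
\begin{proof}
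Write $I=[p_1,p_2]$ and $I'=[p_1',p_2']$. Choose $t\le T$ with $m_t(p_2)-m_t(p_1)\ge r-1$. We may assume $G_{I'}(kt)\le kr$. Put $y=m_t(p_2)-r/4$. By Lemma \ref{lem:poincare}, Lemma \ref{lem:sharp} applies to $F^p_t-y$ on $[p_2,p_2']$ with $W=Ckr$. If $\eta_0\le c_0/4$, then
\[
W^{1-c_0}\le Cr^{1-3c_0/4}<r/4\le E(F^{p_2}_t-y)^+ .
\]
Hence $E(y-F^{p_2'}_t)^+\le Cr^{1-3c_0/4}$. Now \eqref{eq:dense}, with $\Lambda$ a large multiple of $k$, gives $m_{kt}(p_2')\ge k(m_t(p_2)-r/3)$. By symmetry, $m_{kt}(p_1')\le k(m_t(p_1)+r/3)$. Subtract.
\end{proof}

\section{Growth of the gap}\label{sec:gap}

The aim of this section is the following bound.

\begin{PRP}\label{prp:gap}
For every interval $I$,
\[\limsup_{T\to\infty}\frac{\log G_I(T)}{\log T}\ge\frac12 .\]
\end{PRP}

Lemma \ref{lem:widen} cannot be iterated indefinitely, because each use consumes a fixed amount of the interval. We replace it by a step that consumes much less. In $k$ blocks the walk crosses about $\sqrt k$ disjoint slabs, and each slab gives it an independent chance to gain. First we need a starting point.

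\begin{LEM}\label{lem:unbounded}
For every interval $I=[p_1,p_2]$, $G_I(T)\to\infty$.
\end{LEM}
\begin{proof}
Suppose that $G_I$ is bounded. For this proof, obtain the type 1 sites at $p_2$ by adding to those at $p_1$ an independent Bernoulli set of \emph{marked} sites. Quantities without a parameter refer to $p_1$. Fix $K$. Let $q>0$ be the probability that a given ball of radius $K$ is entirely marked, and let $n=\lceil1/q\rceil$.

We have $|X_t|\to\infty$ in probability. If $\beta\neq0$, this follows from the law of large numbers. If $\beta=0$, it follows from the martingale central limit theorem for $X_t\cdot\ell$, since $0<\theta(p_1)<1$. So there are times $t_1<\dots<t_n$ such that the balls of radius $K$ about the $X_{t_j}$ are disjoint with probability at least $\frac12$. Let $\tau$ be the first $j$ whose ball is entirely marked. Then $P(\tau\le n)\ge\frac14$, and $P(\tau=j\mid U,\text{stacks})\le q$.

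Put $T=t_n+K$, $V_j=\pi_{t_j}$ and $V_j^+=V_j+(K,0)$. Monotonicity gives $N^{p_2}_T\ge N_T$ always, and $N^{p_2}_T\ge N_T(V_j^+)$ on the event $\{\tau=j\}\in\F_{V_j}$. Hence
\[
G_I(T)\ge\sum_{j\le n}E\Big[K+F_{T-t_j-K}(\varphi(V_j^+))-F_{T-t_j}(\varphi(V_j));\ \tau=j\Big].
\]
Apply \eqref{eq:seen}, comparing $V_j$ and $V_j^+$ with the corresponding points for $\tilde U$. Replacing each $F$ by its mean then costs at most $Cnq\le2C$, where $C$ does not depend on $K$. By \eqref{eq:additive}, $G_I(T)\ge\frac14(K-m_K-C)-2C$ for large $K$. But $K-m_K\to\infty$ by Corollary \ref{cor:cont}(a), a contradiction.
\end{proof}

\subsection{Independent chances to gain}

\begin{LEM}\label{lem:chances}
Fix an interval $I_0$, a parameter $p_0\in I_0$, and $\vep>0$. Let $p>p_0$ and $1\le H\le T\le L$. Let $k\le L$ be large, and put $T'=(k+1)L$ and $s=G_{I_0}(T')$. Let $B\subset\Z^d$ be a translation-covariant function of $U$, with $q=P(o\in B)$, such that
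\begin{itemize}
\item the event $\{o\in B\}$ depends only on the $U_x$ with $|x\cdot\ell|\le w(L)$;
\item $H\le F^p_T(x)-m_T(p_0)\le3H$ for all $x\in B$.
\end{itemize}
Then for each $\Lambda\ge1$ there is a $U$-measurable $\Pi\in[0,1]$ with
\begin{gather}
E\Pi\ge(1-Ck^{-10})\big(1-(1-q)^{k^{1/2-\vep}}\big),\label{eq:Pi}\\
E\big(m_{T'}(p_0)+H\Pi-F^p_{T'}\big)^+\le Ck\,\mathcal E,\qquad\text{where }\mathcal E=qH/\Lambda+\Lambda^2s.\label{eq:gain}
\end{gather}
\end{LEM}
\begin{proof}
Quantities without a parameter refer to $p_0$.

\emph{Step 1: a gain made from $B$ persists.} For $T\le u\le T'$ put
\[D_u(x)=(m_u+H-F^p_u(x))^+\ind_{\{x\in B\}}.\]
Let $V=\pi^p_T$. By monotonicity, $F^p_u(o)\ge F^p_T(o)+E[F_{u-T}(\varphi(V))\mid U]$. By Lemma \ref{lem:poincare},
\[
E\big[|V-\tilde\pi_T|;o\in B\big]\le2E[F^p_T-F_T;o\in B]+Cs\le6qH+Cs .
\]
Apply Lemma \ref{lem:transport} to $F_{u-T}-m_{u-T}$ with $A=\{o\in B\}$. Together with \eqref{eq:additive}, this gives $ED_u(o)\le C\mathcal E$.

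\emph{Step 2: trial points.} Let $R=\lceil H/\Lambda\rceil$ and
\[Z_l=\tilde\pi_{lL-R}+(0,R),\qquad l=1,\dots,k.\]
These are stopping points on the adapted path $\tilde\pi+(0,R)$, and they are functions of $\tilde U$ and the stacks. Let $\tau$ be the first $l$ with $\varphi(Z_l)\in B$, and put $\Pi=P(\tau\le k\mid U)$.

Take $\lambda=k^{\vep/4}$. By Corollary \ref{cor:cont}(a) and a union bound over starting points, the $k$ blocks of length $L$ that start at the $Z_l$ are all balanced, except with probability $Ck^{-10}$. Apply Lemma \ref{lem:occupation} from each $Z_l$, with $y=Y(Z_l)$, and select points greedily. With probability $1-Ck^{-10}$ we obtain at least $k^{1/2-\vep}$ trial points whose $Y$-values differ pairwise by more than $2w(L)$. Given $\tilde U$ and the stacks, their images lie in $B$ independently. This proves \eqref{eq:Pi}.

\emph{Step 3: the true path passes to the right.} Let $A_l=\{N_{lL}\ge\tilde N_{lL-R}\}$. This is the event that $\pi$ reaches the column of $Z_l$ without first going above its row, so $A_l\in\F_{Z_l}$. If $A_l$ fails, then either
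\[
|N_{lL}-\tilde N_{lL}|\ge\rho R/2\qquad\text{or}\qquad \tilde N_{lL}-\tilde N_{lL-R}\le\rho R/2,
\]
with $\rho$ as in Corollary \ref{cor:cont}(a). The first event has probability at most $Cs/R$, by Lemma \ref{lem:poincare}. For the second, apply Lemma \ref{lem:transport} with $U$ and $\tilde U$ exchanged. Use the progress function with $t=R$ and $\psi(n)=\min(n-\rho R,0)$, and take $V=\tilde\pi_{lL-R}$ and $V'=\pi_{lL-R}$. This gives $E(\rho R-\tilde N_{lL}+\tilde N_{lL-R})^+\le Cs$. Hence $P(A_l^c)\le Cs/R$.

\emph{Step 4: accounting.} The events $S_l=\{\tau=l\}\cap A_l\in\F_{Z_l}$ are disjoint. We have $N^p_{T'}\ge N_{T'}$ always, and $N^p_{T'}\ge N^p_{T'}(Z_l)$ on $S_l$. Therefore
\begin{multline}\label{eq:account}
N^p_{T'}-N_{T'}\ge\sum_l\ind_{S_l}\big(N^p_{T'}(Z_l)-\tilde N_{T'}(Z_l)\big)\\
-\sum_l\ind_{\{\varphi(Z_l)\in B\}}\big(\tilde N_{T'}-\tilde N_{T'}(Z_l)\big)-|N_{T'}-\tilde N_{T'}| .
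\end{multline}
Here we used that $\tilde N_{T'}\ge\tilde N_{T'}(Z_l)$.

Put $u=T'-lL$. On $S_l$, the conditional mean given $\F_{Z_l}$ of the $l$th difference in the first sum is at least
\[
H-D_u(\varphi(Z_l))-|\tilde F_u(\varphi(Z_l))-m_u| .
\]
Since $\varphi(Z_l)$ is independent of $U$, Step 1 gives $ED_u(\varphi(Z_l))\le C\mathcal E$. The last term has mean at most $Cs$, by \eqref{eq:seen} for $\tilde U$ with $V'=\pi_{lL-R}+(0,R)$.

In the second sum, condition on $\tilde U$ and the stacks. The indicator then has mean $q$, so the $l$th term has expectation
\[
q\big(m_{T'}-m_{lL-R}-E\tilde F_u(\varphi(Z_l))\big)\le q(R+Cs),
\]
by \eqref{eq:seen} and \eqref{eq:additive}.

Now take expectations in \eqref{eq:account} given $U$. Use $\sum_l\ind_{S_l}\ge\ind_{\{\tau\le k\}}-\sum_l\ind_{A_l^c}$ and Lemma \ref{lem:poincare}. The left side of \eqref{eq:gain} is then at most $Ck(Hs/R+\mathcal E+qR+s)\le Ck\mathcal E$.
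\end{proof}

\subsection{The induction}

Fix intervals $I_0,I_1,I$, each in the interior of the next. Take $\eta_0$ from Lemma \ref{lem:widen} for the pair $I_0,I_1$. Put $\eta=\eta_0/300$, and fix $0<\vep<\frac1{100}$. Write $J^\delta$ for the closed $\delta$-neighbourhood of $J$.

\begin{LEM}\label{lem:step}
Let $r$ be large, $h=r^\eta$ and $\delta=h^{-\vep}$. Let $J$ be an interval with $I_1\subset J$ and $J^\delta\subset I$. If $G_J(T)\ge r$, then for some $g\ge h^{1/2}$,
\[
G_{J^\delta}\big(g^{2+10\vep}\,T(\log T)^5\big)\ge gr .
\]
\end{LEM}
\begin{proof}
Write $J=[p_-,p_+]$ and fix $p_0\in I_0$. After decreasing $T$, we may assume $m_T(p_+)-m_T(p_-)\ge r-1$; in particular $T\ge r-1$. By symmetry we may also assume $m_T(p_+)-m_T(p_0)\ge r/3$.

Let $T_*=h^{16}T(\log T)^5$. If $G_{I_0}(T_*)\ge rh^{-100}$, then Lemma \ref{lem:widen} with $k=\lceil h^{250}\rceil$ gives the conclusion with $g=h^{150}/4$. So assume
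\begin{equation}\label{eq:smalls}
G_{I_0}(T_*)<rh^{-100}.
\end{equation}

\emph{Choice of a level.} Put $p=p_++\delta$. An increasing event $A$ depending on finitely many sites satisfies $P_{p^\kappa}(A)\le P_p(A)^\kappa$ for $\kappa\ge1$ \cite[Theorem 2.38]{Gri99}. Hence $P_{p_+}(A)\le P_p(A)^{1+c\delta}$. Let
\[
b=\sup_{y\ge r/12}\,yP\big(F^p_T-m_T(p_0)\ge y\big).
\]
If $b\le r/12$, then
\[
\frac r3\le\frac r{12}+\int_{r/12}^\infty(b/y)^{1+c\delta}\,dy\le\frac r{12}+\frac b{c\delta}.
\]
So $b\ge c\delta r$ in all cases.

Let $L=T\lceil\log T\rceil^4$. Define $\hat F(x)$ like $F^p_T(x)$, but counting zero for walks that move more than $w(L)$ in direction $\pm\ell$ by time $T$. By \eqref{eq:azuma}, $F^p_T-1\le\hat F\le F^p_T$. Thus, for some $y\ge r/12$, we have $P(\hat F-m_T(p_0)\ge y/2)\ge c\delta r/y$. Split this event into dyadic ranges. We find $H\in[r/24,T]$ such that the set
\[B=\{x:H\le\hat F(x)-m_T(p_0)<2H\}\]
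has density $q$ with
\begin{equation}\label{eq:qH}
qH\ge c\delta r .
\end{equation}
This set satisfies the hypotheses of Lemma \ref{lem:chances}. We apply that lemma with $\Lambda=h^{27}$ and $k\le2h^5$, so that $T'=(k+1)L\le T_*$. By \eqref{eq:smalls} and \eqref{eq:qH}, the right side of \eqref{eq:gain} is at most $CqHh^{-22}$.

\emph{Case 1: $q\le1/h$.} Take $k=\lceil h^{2+5\vep}\rceil$. Then $k^{1/2-\vep}\ge h$, so \eqref{eq:Pi} gives $E\Pi\ge hq/4$. By \eqref{eq:gain},
\[
m_{T'}(p)-m_{T'}(p_0)\ge hqH/5\ge ch^{1-\vep}r .
\]
The conclusion holds with $g=ch^{1-\vep}$.

\emph{Case 2: $q>1/h$.} Take $k=\lceil h^5\rceil$. Then $k^{1/2-\vep}\ge h^2$, so $E(1-\Pi)\le Ch^{-50}$. With $y=m_{T'}(p_0)+H$, \eqref{eq:gain} gives $E(y-F^p_{T'})^+\le CHh^{-22}$. Let $K=\lceil h^{10}\rceil$, so that $KT'\le T_*$. If $G_{J^\delta}(KT')\le KH$, then \eqref{eq:dense}, with $\Lambda$ a large multiple of $K$, gives
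\[
m_{KT'}(p)\ge K\big(m_{T'}(p_0)+H/2\big).
\]
On the other hand, \eqref{eq:additive} and \eqref{eq:smalls} give $m_{KT'}(p_0)\le K(m_{T'}(p_0)+H/6)$. So in any event $G_{J^\delta}(KT')\ge KH/3$. The conclusion holds with $g=h^{10}/72$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:gap}]
By Lemma \ref{lem:unbounded} we can start with $J=I_1$ and $G_{I_1}(T_0)\ge r_0$, where $r_0$ is as large as we like. Iterating Lemma \ref{lem:step} gives scales $T_j$ and lower bounds $r_j$ with $r_{j+1}\ge r_j^{1+\eta/2}$. The total widening $\sum_jr_j^{-\eta\vep}$ is small when $r_0$ is large, so all the intervals stay inside $I$. Hence $r_j\le G_I(T_j)\le T_j+1$, and in particular $j=O(\log\log T_j)$. Finally,
\[
\log T_j\le\log T_0+(2+10\vep)\log r_j+5j\log\log T_j .
\]
The $\limsup$ is therefore at least $1/(2+10\vep)$. Let $\vep\downarrow0$.
\end{proof}

\section{Strict monotonicity}\label{sec:strict}

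Suppose, for a contradiction, that $\theta(p)$ takes a constant value $\theta$ on an interval $[p_1',p_2']$. By Corollary \ref{cor:cont}(a), $0<\theta<1$. Fix $p_1'<p_1<p_2<p_2'$ and put $S^p_t=N^p_t-\theta t$. Define
\[
\alpha=\inf\big\{a\ge\tfrac12:\ P(S^{p_2}_t>t^a)+P(S^{p_1}_t<-t^a)\text{ is negligible}\big\}\in[\tfrac12,1].
\]
Below we take $a\in(\alpha,1]$, or $a=1$ if $\alpha=1$, and we put
\[
W=W(T)=\tfrac12\min(\theta,1-\theta)\,T^a .
\]
Then $P(S^p_T<-W)$ is negligible for $p\ge p_1$, and $P(S^p_T>W)$ is negligible for $p\le p_2$. When $a=1$ this is Corollary \ref{cor:cont}(b). Let $f^p_T$ be the progress function given by truncating $S^p_T$ to $[-W,W]$.

\begin{LEM}\label{lem:pathwise}
Fix $p\in[p_1,p_2']$, $0<\kappa\le\frac1{40}$ and $\zeta,\vep\in(0,\frac14]$. Let $T^\kappa\le K\le T^{2\kappa}$, $k=\lfloor K^\zeta\rfloor$ and $0\le y\le W$. If $E(y-f^p_T)^+\le K^{-10}W$, then for every $M$,
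\[
P\Big(S^p_{kKT}<\tfrac12kKy-\big(kK^{1/2+\vep}+k^{1/2+\vep}K^a\big)W\Big)\le C_MT^{-M}.
\]
\end{LEM}
\begin{proof}
Let $\Delta_l=S^p_{(l+1)T}-S^p_{lT}$ for $0\le l<K$. By a union bound over starting points, all $\Delta_l\ge-W$ outside a negligible event. On the remaining event, if some $S^p_{lT}$ exceeds $2KW$, then $S^p_{KT}\ge KW\ge Ky$. Otherwise all the events $A_l=\{|S^p_{lT}|\le2KW\}$ occur, and $S^p_{KT}$ is at least the sum of the $\Delta_l$ truncated to $[-W,W]$.

The truncated increments have conditional means $f^p_T(X_{lT})$. Apply Lemma \ref{lem:transport} with $\Lambda=K^3$, taking for $V'$ a lattice point nearest to $lT(\theta,1-\theta)$. Since $K^8\le CW$,
\[
\sum_{l<K}E\big[(y-f^p_T(X_{lT}))^+;A_l\big]\le CK\big(K^{-2}W+K^6(1+K^{-10}W)\big)\le CW/K .
\]
The inequalities of Markov and Azuma now give
\[
P\big(S^p_{KT}<Ky-K^{1/2+\vep/2}W\big)\le C/K .
\]

Apply Lemma \ref{lem:renorm} to $k$ blocks of length $KT$, with $\vep/6$ in place of $\vep$ and
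\[
n_0=\lceil\theta KT-K^aW\rceil,\qquad n_1=\max\big(n_0,\lceil\theta KT+Ky-K^{1/2+\vep/2}W\rceil\big).
\]
Here $q_0$ is negligible, $k^2q_1\le CK^{-1/2}$, and $n_1-n_0\le Ky+K^aW+1$. The integer $M$ in that lemma is arbitrary, so the result follows.
\end{proof}

We next show that the quenched means attain the exponent $\alpha$.

\begin{LEM}\label{lem:attained}
Let $D(T)=E(F^{p_2}_T-\theta T)^++E(F^{p_1}_T-\theta T)^-$. Then
\[\alpha':=\limsup_{T\to\infty}\frac{\log D(T)}{\log T}\ge\alpha .\]
\end{LEM}
\begin{proof}
Since $m_T(p_2)-m_T(p_1)\le D(T)$, Proposition \ref{prp:gap} gives $\alpha'\ge\frac12$. Suppose $\alpha'<\alpha$. Fix $0<\kappa<(\alpha-\alpha')/20$ and put $\zeta=\vep=\frac12(\alpha-\frac12)>0$. For large $t$ let
\[
K=\lfloor t^{3\kappa/2}\rfloor,\qquad k=\lfloor K^\zeta\rfloor,\qquad T=\lfloor t/(kK)\rfloor .
\]
Then $T^\kappa\le K\le T^{2\kappa}$ and
\[
E(f^{p_1}_T)^-\le D(T)+TP(S^{p_1}_T>W)\le K^{-10}W .
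\]
So Lemma \ref{lem:pathwise} applies at $p_1$ with $y=0$. Since $a\ge\frac12+2\zeta$,
\[
kK^{1/2+\vep}+k^{1/2+\vep}K^a\le2k^{-\zeta/2}(kK)^a .
\]
Also $0\le t-kKT\le t^{1/4}$. Hence $P(S^{p_1}_t<-t^{a-c'}-t^{1/4})$ is negligible, for some $c'>0$ that does not depend on $a$. By symmetry, so is $P(S^{p_2}_t>t^{a-c'}+t^{1/4})$. Taking $a<\alpha+c'$ contradicts the definition of $\alpha>\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $\theta(0)=0$ and $\theta(1)=1$. The function $\theta$ is non-decreasing by monotonicity, and continuous by Corollary \ref{cor:cont}. It remains to reach a contradiction from the assumption of this section.

By Lemma \ref{lem:attained} and symmetry, we may assume that the first term of $D(T)$ has upper growth exponent at least $\alpha$. Take $c_0$ from Lemma \ref{lem:sharp} for the interval $[p_2,p_2']$. Put $\kappa=c_0/50$, and choose $a\le\alpha+\kappa/100$. For infinitely many $T$,
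\[
E(f^{p_2}_T)^+\ge E(F^{p_2}_T-\theta T)^+-TP(S^{p_2}_T>W)\ge T^{\alpha-\kappa/100}.
\]
For such $T$, taken large, put $K=\lceil T^\kappa\rceil$ and $y=K^{-1/20}W$. The right side is at least $2y$. Since $W^{c_0}\ge cT^{25\kappa}$, we have
\[
E(f^{p_2}_T-y)^+\ge y>K^{-10}W\ge(2W)^{1-c_0}.
\]
Lemma \ref{lem:sharp}, applied to $f^p_T-y$ with the bound $2W$, therefore gives
\[E(y-f^{p_2'}_T)^+\le K^{-10}W.\]

Now apply Lemma \ref{lem:pathwise} at $p_2'$, with $\zeta=\frac14$ and $\vep=\frac1{100}$. The term $\frac12kKy=\frac12kK^{0.95}W$ dominates both $kK^{0.51}W$ and $k^{0.51}K^aW$. So with $t=kKT$ and $T$ large,
\[
P\big(N^{p_2'}_t<\theta t+2\big)\le t^{-50}.
\]
Finally apply Proposition \ref{prp:criterion} with a constant $\rho$, and with $(t,\,t^5,\,\theta+2/t)$ in place of $(T,k,x)$. It gives
\[
\theta(p_2')\ge\theta+2/t-t^{-5/4}>\theta,
\]
which is the required contradiction.
\end{proof}

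Corollary \ref{cor:zero} is immediate from Theorem \ref{thm:main}.

\section{Consequences for uniform RWRE}\label{sec:uniform}

A 2-valued RWRE is \emph{uniform} if each $\gamma^i$ is the uniform law on $E^i$. The table of planar models in the 2011 version of \cite{HS14} contains seven conjectures about the zeros of the velocity. All seven models satisfy \eqref{eq:H}, and Corollary \ref{cor:zero} gives the conclusions in Table \ref{tab:walks}.

\begin{table}[ht]
\begin{tabular}{l|l|l}
$E^1$ & $E^2$ & $v[p]=o$ if and only if\\ \hline
$\uparrow\ \rightarrow$ & $\downarrow\ \leftarrow$ & $p=\frac12$\\
$\downarrow\ \leftarrow\ \rightarrow$ & $\uparrow\ \leftarrow\ \rightarrow$ & $p=\frac12$\\
$\downarrow\ \leftarrow\ \rightarrow$ & $\uparrow$ & $p=p_c$, for a single $p_c\in(0,1)$\\
$\downarrow\ \leftarrow\ \rightarrow$ & $\uparrow\ \downarrow$ & $p=0$\\
all four steps & $\uparrow$ & $p=1$\\
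all four steps & $\uparrow\ \rightarrow$ & $p=1$\\
all four steps & $\downarrow\ \leftarrow\ \rightarrow$ & $p=1$
\end{tabular}
\medskip
\caption{Zeros of the velocity for planar uniform RWRE.}\label{tab:walks}
\end{table}

Our arguments do not decide whether the walks in the first three rows are recurrent at the zero of the velocity, nor whether $p_c\ne\frac34$ in the third row. Both statements are also conjectured in \cite{HS14}.

\end{document}
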